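\documentclass[aps,onecolumn,amsmath,letterpaper]{revtex4}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Exact Phase Diagram of Low Density Parity Check Codes
at Large Finite Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine rigorously the equilibrium phase diagram of regular low
density parity check (LDPC) codes, at all temperatures and noise levels,
for every sufficiently large fixed connectivity. The free energy of the
incorrect codewords is given by the Replica Symmetric (RS) formula down to
the temperature at which the RS entropy vanishes, and is constant below it.
This is the frozen one step Replica Symmetry Breaking (RSB) solution
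conjectured by Montanari in 2001. For the binary symmetric channel (BSC) we
locate the boundaries between the ferromagnetic, paramagnetic and glassy
phases. They meet on the Nishimori line, and the reentrance of the RS
critical line is an artifact. The theorem covers symmetric channels and
decoding metrics with finitely many values. It also gives the exact
threshold of mismatched decoding and the exact distortion of the code as a
quantizer. No replicas are used.
\end{abstract}
\maketitle

\section{Introduction}

A disordered ferromagnet can lose its order to a paramagnet, which wins by
its entropy, or to a glass, which wins by its energy. On sparse random
graphs the replica and cavity methods predict where each of these happens.
Few of the resulting phase diagrams have been proved over their whole
extent, the usual obstacle being the glassy region.

Gallager's LDPC codes~\cite{Gallager} are a natural test case, for two
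reasons. Their decoding problem is a finite-connectivity spin model in a
random field~\cite{Sourlas,KMS}, and every part of its phase diagram has an
operational meaning. The Nishimori line~\cite{Nishimori} describes a
receiver who knows the noise level. Other temperatures describe a receiver
who misjudges it, and the ground state describes the search for the nearest
codeword.

Montanari~\cite{Montanari} solved the model in the limit of infinite
connectivity, where it reduces to a Random Energy Model~\cite{Derrida}. He
argued by the replica method that the same freezing mechanism is exact at
finite connectivity, and this frozen ansatz has been widely used
since~\cite{MR,NSB,Huang}. Migliorini and Saad~\cite{MS} computed the
finite-connectivity RS diagram numerically at all temperatures and found
reentrant critical and dynamical lines. They then used a factorized one
step RSB approximation, which removed the reentrance of the dynamical line.

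Rigorous work has mostly concerned the Nishimori line. There one has
interpolation bounds~\cite{Tight}, exactness of the RS formula at low
noise~\cite{KM}, and the Maxwell construction for a large class of
ensembles~\cite{GMU}. The result closest to ours is that of Macris and
Vuffray~\cite{MV}. They prove the Bethe formula for odd variable degree and
any received word, provided the field is sufficiently weak. This covers a
strip at high temperature, away from the phase boundaries. At low
temperature, moment estimates reach the random-coding values as the
connectivity diverges~\cite{MB,MY,MRRSW}, but do not give the exact values
at fixed connectivity. The ground state has been treated rigorously for
cycle codes~\cite{BBCR}, and spin-glass order has been proved in the
different model with soft checks and no field~\cite{Placke}. To our
knowledge, neither the freezing transition nor the free energy below it has
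been established at finite connectivity.

Here we prove the frozen formula for all check degrees $K\ge K_0$. The
constant $K_0$ is independent of the temperature and, for the BSC, of the
noise level. The limit $K\to\infty$ is not taken, so the result contains
all finite-connectivity corrections. We do not evaluate $K_0$, and the
small degrees studied numerically in~\cite{MS} are not covered.

We expand the partition function over sets of parity checks. Small sets are
summed by a polymer expansion. Duality was combined with cluster expansions
in~\cite{KM}, and expansion of the graph was used to control small polymers
in~\cite{MV}. The new step concerns the large sets, whose cancellation must
be followed all the way to zero entropy. We add the checks in blocks of
geometrically decreasing size and treat each block as a random hash, in the
spirit of~\cite{ILL}. The error made in a block is then proportional to the
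size of that block, and so is the entropy still available to absorb it.

Section~\ref{sec:model} introduces the model. Section~\ref{sec:RS} presents
the RS equations and the expansion that produces them. In
section~\ref{sec:RSB} we state and prove the frozen formula and derive the
BSC phase diagram. Section~\ref{sec:disc} discusses what remains open, and
three appendices contain the supporting proofs.

\section{The Model}
\label{sec:model}

There are $N$ spins $S_i=\pm1$ with $C$ sockets each, and $M=\kappa N$
checks with $K$ sockets each. Here $\kappa=C/K$, and $R=1-\kappa$ is the
design rate. The two sets of sockets are matched uniformly at random. Let
$\chi_\mu(S)$ be the product of the spins on the sockets of check $\mu$.
The code and its partition function are
\begin{equation}
\cC=\{S:\chi_\mu(S)=1\ \hbox{for all }\mu\},\qquad
Z(b)=\sum_{S\in\cC}e^{b\cE(S)},\qquad \cE(S)=\sum_i h_iS_i ,
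\end{equation}
with $b\ge0$. The fields $h_i$ are independent copies of a variable $h$,
and are independent of the graph. The transmitted word is
${\bf 1}=(1,\dots,1)$. We write $\cC^*=\cC\setminus\{{\bf 1},-{\bf 1}\}$
and let $Z^*(b)$ be the sum restricted to $\cC^*$.

\subsection{Channels}

For the BSC, $h=-1$ with probability $p\le1/2$ and $h=1$ otherwise. In the
notation of~\cite{MS}, $b=\beta F$ with $F(p)=\frac12\ln\frac{1-p}{p}$.
Thus $1/b$ is the prior temperature, and $b=F(p)$ is the Nishimori line.
For another symmetric channel, $h$ is the score that the decoder gives to
the transmitted value of a bit. It need not be a log-likelihood ratio.

We fix $\kappa_0\in(0,1)$ and assume that $\kappa_0\le\kappa<1$. We also
assume that $h$ takes finitely many values in $[-1,1]$, with $\E h\ge0$ and
$\mathbb P(h=0)<\kappa_0$. The degree $K$ is taken larger than a constant
$K_0$ that depends only on $\kappa_0$ and the law of $|h|$. The same is
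true of the positive constants $c,c'$ below. All limits are $N\to\infty$ at
fixed $C,K$, and ``w.h.p.'' means with probability tending to one. The
graph has no repeated edge with probability bounded away from zero, so our
results also hold for simple graphs.

\subsection{The Random Graph}

Let $H$ be the binary entropy in nats. Fix $0<d<1/8$ with
$H(4d)\le10^{-4}\kappa_0$, and $q>0$ with $2(5q)^{d/8}\le e^{-50}$. Put
\begin{equation}
\alpha=K^{-3},\qquad \eps=K^{-4}.
\end{equation}
Write $\bar S=N^{-1}\sum_iS_i$, and call $S$ {\em balanced} if
$|\bar S|\le1-2d$. For a set $u$ of checks, let $\bar S_u$ be the mean of
$S$ over the sockets of $u$. Let $\delta(u)$ be the set of spins joined to
$u$ by an odd number of edges, so that
\begin{equation}
\chi_u(S):=\prod_{\mu\in u}\chi_\mu(S)=\prod_{i\in\delta(u)}S_i .
\end{equation}
Products $SS'$ of configurations are taken componentwise.

\begin{lemma}\label{lem:graph}
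W.h.p.\ the graph has the following properties.

(a) If $|u|\le\alpha M$, then $|\delta(u)|\ge K|u|/2$.

(b) Every word of $\cC^*$ is balanced.

(c) For every set $Q$ of checks, at most $2e^{|Q|/100}$ unbalanced
configurations satisfy all the checks outside $Q$.

(d) For every $S$, at most $qM$ checks $\mu$ have
$|\bar S_{\{\mu\}}-\bar S|>d/4$.
\end{lemma}

The proof is in Appendix A. We shall often use the following
{\em comparison with independent sockets}. A random arrangement of $n$
letters from an alphabet of size at most four is an independent sequence
with the same letter frequencies, conditioned on an event of probability at
least $(n+1)^{-4}$~\cite{CT}. Upper bounds on probabilities may therefore
be computed with independent sockets, at the cost of a factor $e^{o(N)}$.

\section{Replica Symmetric Theory}
\label{sec:RS}

\subsection{Saddle Point Equations}

The entropy of an uncoupled spin,
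$s_0(b)=\E[\ln2\cosh bh-bh\tanh bh]$, decreases to $\mathbb P(h=0)\ln2$ as
$b\to\infty$. Fix $\bar b>1$ with $s_0(\bar b-1)<\kappa_0\ln2$. For
$0\le b\le\bar b$, the RS equations~\cite{KMS,Montanari,MS} are the
equalities in law
\begin{equation}
x=bh+\sum_{j=1}^{C-1}\hat x_j,\qquad
\tanh\hat x=\prod_{k=1}^{K-1}\tanh x_k ,
\label{eq:rs}
\end{equation}
where the variables on each right-hand side are independent. They have
exactly one solution with $|\hat x|\le1/C$, and it is reached by iteration
from $\hat x=0$ (Appendix B). On this solution define
\begin{equation}
\phi(b)=\E\ln\sum_{S=\pm1}e^{bhS}\prod_{j=1}^{C}\frac{1+S\tanh\hat x_j}{2}
-\kappa(K-1)\,\E\ln\frac{1+\prod_{k=1}^K\tanh x_k}{2}.
\label{eq:phi}
\end{equation}
The RS free energy is $-\phi(b)/b$, and the RS entropy is
$s(b)=\phi(b)-b\phi'(b)$.

\subsection{Expansion in the Parity Checks}

The indicator of the code is $2^{-M}\sum_u\chi_u$. With complex fields
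$z_i$ in place of $bh_i$, this gives
\begin{equation}
\sum_{S\in\cC}e^{\sum_iz_iS_i}
=2^{-M}\prod_i2\cosh z_i\ \sum_u\prod_{i\in\delta(u)}\tanh z_i .
\label{eq:dual}
\end{equation}
We work in the domain $\mathcal D$ where $|{\rm Re}\,z_i|\le\bar b+1$ and
$|{\rm Im}\,z_i|\le1/2$. There $|\tanh z_i|\le\theta$ for a constant
$\theta<1$, because
$|\tanh(x+\ii y)|^2=(\sinh^2x+\sin^2y)/(\sinh^2x+\cos^2y)$.

Two checks are adjacent if they share a spin. A {\em polymer} $\gamma$ is a
connected set of at most $\alpha M$ checks. Two polymers are incompatible,
$\gamma\nsim\gamma'$, if their union is connected. The activity of a
polymer is
\begin{equation}
W(\gamma)=\prod_{\mu\in\gamma}\lambda_\mu\prod_{i\in\delta(\gamma)}\tanh z_i ,
\qquad |\lambda_\mu|\le e ,
\end{equation}
with $\lambda_\mu=1$ unless stated otherwise. Let $\Xi(z)$ be the sum of
$\prod W(\gamma)$ over families of pairwise compatible polymers. This is
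the last sum in~(\ref{eq:dual}), restricted to sets $u$ whose components
are polymers.

By Lemma~\ref{lem:graph}(a), $|W(\gamma)|\le(e\theta^{K/2})^{|\gamma|}$. A
check has fewer than $K^2$ neighbors, so it lies in at most $(eK^2)^j$
polymers of size $j$~\cite{BCKL}. Hence, for every polymer $\gamma_0$,
\begin{equation}
\sum_{\gamma\nsim\gamma_0}|W(\gamma)|e^{(1+\eps)|\gamma|}
\le|\gamma_0|K^2\sum_{j\ge1}\big(e^4K^2\theta^{K/2}\big)^j\le\eps|\gamma_0| .
\end{equation}
Under this condition the Koteck\'y--Preiss theorem~\cite{KP} states that
$\Xi\neq0$ and $\ln\Xi=\sum_\Gamma\Phi(\Gamma)$. The sum runs over
clusters, that is, sets of polymers connected by incompatibility. Each
$\Phi(\Gamma)$ is an analytic function of the activities in $\Gamma$, real
when they are real. With $\|\Gamma\|=\sum_{\gamma\in\Gamma}|\gamma|$, the
theorem also gives, for every check $\mu$,
\begin{equation}
\sum_{\Gamma\ {\rm containing}\ \mu}|\Phi(\Gamma)|\,e^{\|\Gamma\|}\le\eps .
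\label{eq:kp}
\end{equation}
In particular $|\ln\Xi|\le\eps M$. Moreover, if we change, within these
bounds, only the activities of polymers that meet a given set of $n$
checks, then
\begin{equation}
|\Delta\ln\Xi|\le2\eps n .
\label{eq:lip}
\end{equation}
Define
\begin{equation}
Z_0(b)=2^{-M}\,\Xi(bh)\prod_i2\cosh bh_i .
\end{equation}

\begin{lemma}\label{lem:bethe}
For $0\le b\le\bar b$, $N^{-1}\ln Z_0(b)\to\phi(b)$ in probability. The
function $\psi(b)=\phi(b)-\E\ln2\cosh bh+\kappa\ln2$ is analytic, with
$|\psi|\le\eps$, $|\psi'|\le2\eps$ and $|\psi''|\le8\eps$. Also
\begin{equation}
\phi'(b)=\E\Big[h\tanh\Big(bh+\sum_{j=1}^C\hat x_j\Big)\Big].
\label{eq:energy}
\end{equation}
\end{lemma}

The proof is in Appendix B.

\subsection{The Zero-Entropy Point}

Lemma~\ref{lem:bethe} gives $0<\phi''\le2$ on $[0,\bar b]$, so $s$ is
strictly decreasing. Since $s(0)=R\ln2>0$ and $s(\bar b-1)<0$, the entropy
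has a unique zero $b_g\in(0,\bar b-1)$. Because $(\phi/b)'=-s/b^2$, this is
also the unique minimizer of $\phi(b)/b$. We put
\begin{equation}
e_g=\phi'(b_g)=\frac{\phi(b_g)}{b_g}=\min_{0<b\le\bar b}\frac{\phi(b)}{b}.
\label{eq:eg}
\end{equation}
For $b>b_g$ the RS entropy is negative, so the RS formula cannot hold.

\section{Replica Symmetry Breaking}
\label{sec:RSB}

The frozen ansatz~\cite{Montanari} takes the Parisi parameter to be $b_g/b$
for $b>b_g$, with pure states that are single codewords. It predicts
\begin{equation}
\phi^*(b)=\begin{cases}\phi(b),& 0\le b\le b_g,\\ b\,e_g,& b\ge b_g.\end{cases}
\label{eq:frozen}
\end{equation}
Our main result is that this prediction is exact.

\begin{theorem}\label{thm:main}
Under the assumptions of section~\ref{sec:model}, for all $K\ge K_0$ and
all $b\ge0$, in probability,
\begin{equation}
\frac1N\max_{S\in\cC^*}\cE(S)\to e_g,\qquad
\frac1N\ln Z^*(b)\to\phi^*(b),\qquad
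\frac1N\ln Z(b)\to\max\{b\,\E h,\ \phi^*(b)\}.
\end{equation}
For $b<b_g$, more precisely, $Z^*(b)/Z_0(b)$ tends to $2$ if $C$ is even
and to $1$ if $C$ is odd. For $0<e<e_g$, the number of words of $\cC^*$
with $\cE\ge Ne$ is $e^{N\Sigma(e)+o(N)}$, where the complexity is
$\Sigma(e)=\min_{0\le b\le b_g}[\phi(b)-be]$.
\end{theorem}

In particular, the decoder that maximizes $\cE$ over the code succeeds
w.h.p.\ if $\E h>e_g$ and fails w.h.p.\ if $\E h<e_g$. This holds whether
or not its metric matches the channel.

\subsection{Adding the Checks in Blocks}

Fix $T\ge2$, independent of $N$. We choose it later, and $K_0$ will not
depend on it. Take integers $r_t=(3/4)^{t-1}M+O(1)$ for $1\le t\le T$, with
$r_1=M$ and $r_T$ odd, and put $r_{T+1}=0$. Let $Q_t$ be the set of the
last $r_t$ checks, and call $B_t=Q_t\setminus Q_{t+1}$ the $t$-th block.
Let $\cC_t$ be the set of configurations that satisfy all checks outside
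$Q_t$. Thus $\cC_1$ is the whole cube and $\cC_{T+1}=\cC$.

A set $u$ of checks is {\em heavy} in $B_s$ if $|u\cap B_s|>\alpha|B_s|$.
It is {\em light} if it is heavy in no block. There are at most
$e^{H(\alpha)M}$ light sets. Put
\begin{equation}
L_t(S)=2^{-M}\sum_{u\ {\rm light},\ u\cap Q_t=\emptyset}\chi_u(S).
\end{equation}

Let $f:\{\pm1\}^N\to[0,1]$ be a weight that may depend on the fields but
not on the graph. We require $f(S)=0$ unless $S$ is balanced and
$(\prod_iS_i)^C=1$. The last expression is the product of all the checks,
so it equals one on $\cC$. Define
\begin{equation}
X_t=\sum_{S\in\cC_t}f(S),\qquad \Lambda_t=\sum_Sf(S)L_t(S),\qquad
Y_t=2^{-r_t}X_t\ \ (t\le T),\qquad Y_{T+1}=\tfrac12X_{T+1}.
\end{equation}

For $t\le T$, $Y_t$ is the sum of $2^{-M}\sum_Sf(S)\chi_u(S)$ over all $u$
disjoint from $Q_t$. A set and its complement give the same term, by the
parity condition on $f$. Hence $Y_{T+1}$ is the sum of the same terms over
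all $u$ with $|u\cap B_T|<r_T/2$.

Now classify each $u$ that is not light by the last block $B_s$ in which it
is heavy. The sum over the earlier blocks is unrestricted, and it restores
the indicator of $\cC_s$. This gives the exact identity
\begin{equation}
Y_t=\Lambda_t+\sum_{s<t}2^{-r_s}D_{s,t},\qquad
D_{s,t}=\sum_{S\in\cC_s}f(S)\sum_{w\in\cU_{s,t}}\chi_w(S).
\label{eq:identity}
\end{equation}
Here $\cU_{s,t}$ consists of the sets $w\subset Q_s\setminus Q_t$ that are
heavy in $B_s$ and in no later block. For $s=T$ we also require
$|w|<r_T/2$. Every $w\in\cU_{s,t}$ has $\alpha r_s/5\le|w|\le r_s/2$.
Moreover,
\begin{equation}
|\cU_{s,t}|\le2^{r_s/4}e^{r_s/100}\quad(s<T),\qquad
|\cU_{T,T+1}|\le2^{r_T}.
\label{eq:usize}
\end{equation}

The light sets are controlled through
$A_t(z)=\sum_Se^{\sum_iz_iS_i}L_t(S)$.

\begin{lemma}\label{lem:light}
Let $0\le b\le\bar b$. W.h.p.\ $A_{T+1}(bh)=(1+o(1))Z_0(b)$. Also, for all
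$t$, all real $y$ and $\eta\in\{0,1\}$, the fields
$z_i=(b+\ii y)h_i+\ii\eta\pi/2$ satisfy
\begin{equation}
|A_t(z)|\le2e^{2\eps r_t}Z_0(b).
\end{equation}
For $y=0$ and $\eta=1$, they satisfy $|A_t(z)|\le e^{-cN}Z_0(b)$.
\end{lemma}

The proof is in Appendix C. Up to a phase, taking $\eta=1$ inserts the
factor $\prod_iS_i$ in the sum.

\subsection{Cancellation of the Heavy Sets}

We condition on the fields. Let $\cF_s$ record the edges of the checks
outside $Q_s$. It determines $\cC_s$ and the pool of spin sockets left for
$Q_s$. Given $\cF_s$, this pool is matched to $Q_s$ uniformly.

Call $S$ {\em $s$-exceptional} if it is balanced but
$|\bar S_{Q_s}|>1-d$. This property is determined by $\cF_s$, and no
configuration is $1$-exceptional. The pool may be very small, so
exceptional words do exist. We first show that they carry little weight.

\begin{lemma}\label{lem:exc}
W.h.p., for $2\le s\le T$, the sum of $f(S)$ over the $s$-exceptional
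$S\in\cC_s$ is at most $X_{s-1}e^{-10r_s+o(N)}$. The sum of $f(S)f(S')$
over the pairs in $\cC_s$ for which one of $S$, $S'$, $SS'$ is
$s$-exceptional is at most $X_{s-1}^2e^{-10r_s+o(N)}$.
\end{lemma}

\noindent{\em Proof.} Write $B=B_{s-1}$, so that $|B|=r_s/3+O(1)$. If $V$
is $s$-exceptional then $|\bar V_{Q_s}-\bar V|>d$. Hence
\begin{equation}
|\bar V_B-\bar V|>d/2\qquad\hbox{or}\qquad|\bar V_B-\bar V_{Q_s}|>d/2 .
\end{equation}

For the first event, condition on the graph up to a relabeling of the
checks outside $Q_s$. This fixes $\cC_s$ and whether
Lemma~\ref{lem:graph}(d) holds, and we assume that it does. The block $B$
is then a uniform subset of at least $M/5$ checks. At most a fraction $5q$
of these have $|\bar V_{\{\mu\}}-\bar V|>d/4$. The event requires at least
$d|B|/8$ such checks in $B$. Its probability is therefore at most
$2^{|B|}(5q)^{d|B|/8}\le e^{-10r_s}$.

For the second event, condition on $\cF_{s-1}$, which fixes
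$\cC_{s-1}\supset\cC_s$. The pool of $Q_{s-1}$ is split uniformly between
$B$ and $Q_s$. On the event, one of the two means differs from the pool
mean by more than $d/4$. Hoeffding's inequality for sampling without
replacement~\cite{Hoeffding} bounds the probability by
$4e^{-Kd^2|B|/32}\le e^{-10r_s}$.

Apply these bounds to $V=S,S',SS'$. Sum the first over $\cC_s$ and the
second over $\cC_{s-1}$, and use $X_s\le X_{s-1}$. Markov's inequality
under each conditioning, with a factor $N$, completes the proof.
\hfill$\square$

\medskip
Next we bound the second moment of $D_{s,t}$. Suppose that the means of
$S$, $S'$ and $SS'$ on the pool of $Q_s$ all have modulus at most $1-d$.
Put $\rho=[1+(1-d)^2]/2<1$. We claim that, for $w,w'\in\cU_{s,t}$,
\begin{equation}
\big|\E[\chi_w(S)\chi_{w'}(S')\mid\cF_s]\big|
\le e^{o(N)}\rho^{K(|w|+|w'|)/2}.
\label{eq:swap}
\end{equation}

Since $|w|\le r_s/2$, we may pair each socket of $w$ with a distinct socket
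of $Q_s\setminus w$. In the product $\chi_w(S)\chi_{w'}(S')$, the first
socket of a pair reads $S$ or $SS'$, and the second reads $1$ or $S'$.
Exchanging the spins $i,j$ attached to the two sockets therefore multiplies
the product by $V_iV_j$. Here $V$ is $S$ or $SS'$, the choice being fixed
for each pair.

If some pair has $V_i\ne V_j$, exchange the first such pair. This is a
measure-preserving involution that reverses the sign of the product. The
expectation is thus bounded in modulus by the probability that $V_i=V_j$ in
all $K|w|$ pairs. By comparison with independent sockets, this is at most
$e^{o(N)}\rho^{K|w|}$. The same argument applies to $w'$, and
(\ref{eq:swap}) follows.

Since $|w|\ge\alpha r_s/5$ on $\cU_{s,t}$, we have
\begin{equation}
\sum_{w\in\cU_{s,t}}\rho^{K|w|/2}
\le e^{-\alpha r_s/5}\big(1+e\rho^{K/2}\big)^{r_s}\le e^{-\alpha r_s/6}.
\end{equation}
Two kinds of pairs $S,S'\in\cC_s$ of positive weight are not covered
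by~(\ref{eq:swap}). In the first kind $SS'$ is unbalanced. Since
$SS'\in\cC_s$ and $f\le1$, Lemma~\ref{lem:graph}(c) bounds their weight by
$2e^{r_s/100}X_s$. The second kind is that of Lemma~\ref{lem:exc}. Both
weights are determined by $\cF_s$, and for both kinds we bound the sum over
$w,w'$ by $|\cU_{s,t}|^2$. Markov's inequality given $\cF_s$ now shows that
w.h.p.
\begin{equation}
D_{s,t}^2\le e^{o(N)}\Big[e^{-\alpha r_s/3}X_s^2
+|\cU_{s,t}|^2\big(e^{r_s/100}X_s+e^{-10r_s}X_{s-1}^2\big)\Big],
\label{eq:second}
\end{equation}
where $X_0=0$. The right-hand side contains the actual weights $X_s$, and
not their averages over the graph. This is why the estimate stays sharp.

\begin{lemma}\label{lem:heavy}
Let $t^*\in\{T,T+1\}$. Let $\nu$ be a real number with
$\nu N\ge-r_{T-1}/5$, and with $\nu N\ge r_T$ if $t^*=T+1$. Suppose that
w.h.p.
\begin{equation}
|\Lambda_t|\le e^{\nu N+2\eps r_t+o(N)}\qquad(t\le t^*).
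\label{eq:hyp}
\end{equation}
Then w.h.p.
$|Y_t-\Lambda_t|\le e^{\nu N-\alpha r_{t-1}/8+o(N)}$ for $2\le t\le t^*$.
In particular, $Y_t$ obeys the bound~(\ref{eq:hyp}).
\end{lemma}

\noindent{\em Proof.} We have $Y_1=\Lambda_1$. Assume that $Y_s$ obeys
(\ref{eq:hyp}) for all $s<t$. Multiply~(\ref{eq:second}) by $4^{-r_s}$ and
bound its three terms, omitting factors $e^{o(N)}$.

The first term is at most
$e^{2\nu N-\alpha r_s/3+4\eps r_s}\le e^{2\nu N-\alpha r_s/4}$.

The second is $|\cU_{s,t}|^22^{-r_s}e^{r_s/100}Y_s$. By~(\ref{eq:usize}),
it is at most $e^{\nu N-0.3r_s}$ for $s<T$, and at most
$e^{\nu N+0.8r_T}$ for $s=T$. The conditions on $\nu$ bound both by
$e^{2\nu N-0.1r_s}$.

The third is at most
$4^{r_{s-1}}e^{-10r_s}Y_{s-1}^2\le e^{2\nu N-8r_s}$.

Hence $2^{-r_s}|D_{s,t}|\le e^{\nu N-\alpha r_s/8+o(N)}$ for every $s<t$.
Inserting this in~(\ref{eq:identity}) completes the induction.
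\hfill$\square$

\subsection{The Ground State and the Free Energy}

We now prove Theorem~\ref{thm:main}. Take $e_1>e_g$, close enough to $e_g$
that $\nu_1=-b_g(e_1-e_g)$ satisfies $|\nu_1|<\kappa/6$. Put
$\xi(S)=\cE(S)-Ne_1$. We use weights of the form
\begin{equation}
f(S)=g(\xi(S))\ \frac{1+(\prod_iS_i)^C}{2}\ \mathbb I[S\hbox{ balanced}],
\qquad 0\le g\le1 .
\end{equation}
Dropping the last factor changes $\Lambda_t$ by at most
$2e^{H(d)N}2^{-M}e^{H(\alpha)M}\le e^{-M/2}$, which is smaller than
$e^{\nu_1N}$.

For $0\le b<b_g$ and $\omega=b_g+\ii y$, the residue theorem gives
\begin{equation}
(1-e^{-\xi})_+=\int_{-\infty}^{\infty}\frac{dy}{2\pi}\,
\frac{e^{\omega\xi}}{\omega(\omega+1)},\qquad
(e^{b\xi}-1)_+=\int_{-\infty}^{\infty}\frac{dy}{2\pi}\,
\frac{b\,e^{\omega\xi}}{\omega(\omega-b)} .
\label{eq:contour}
\end{equation}
Both integrals converge absolutely. Sum either function against $L_t$, with
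or without the factor $\prod_iS_i$. By Lemmas~\ref{lem:bethe}
and~\ref{lem:light}, the modulus of the result is at most
\begin{equation}
O(1)\,e^{2\eps r_t}Z_0(b_g)e^{-b_gNe_1}=e^{\nu_1N+2\eps r_t+o(N)} .
\label{eq:tail}
\end{equation}

\medskip\noindent{\em No codeword lies beyond $e_g$.} Take
$g(\xi)=(1-e^{-\xi})_+$. By~(\ref{eq:tail}), the bound~(\ref{eq:hyp}) holds
with $\nu=\nu_1<0$. Let $T$ be the first index with
$(3/4)^{T-1}\kappa<6|\nu_1|$. Then $T\ge2$ and $r_{T-1}\ge5|\nu_1|N$, so
Lemma~\ref{lem:heavy} applies with $t^*=T$.

Given $\cF_T$, consider a balanced word of $\cC_T$ that is not
$T$-exceptional. It satisfies the remaining checks with probability at most
\begin{equation}
e^{o(N)}\Big[\frac{1+(1-d)^K}{2}\Big]^{r_T}\le2^{-r_T}e^{\eps r_T+o(N)} .
\end{equation}
By Markov's inequality, these words contribute at most
$e^{\nu_1N+3\eps r_T+o(N)}$ to $X_{T+1}$, w.h.p. This tends to zero because
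$r_T\le6|\nu_1|N+O(1)$. By Lemma~\ref{lem:exc}, the exceptional words
contribute at most $2^{r_{T-1}}Y_{T-1}e^{-10r_T+o(N)}\le e^{\nu_1N+o(N)}$.

Thus $X_{T+1}\to0$. By Lemma~\ref{lem:graph}(b), any word of $\cC^*$ with
$\xi\ge1$ would contribute more than $1/2$, so there is none. Since $e_1$
is arbitrarily close to $e_g$, the maximum $\cE_{\max}$ of $\cE$ on $\cC^*$
satisfies
\begin{equation}
\cE_{\max}\le Ne_g+o(N)\qquad\hbox{w.h.p.}
\label{eq:upper}
\end{equation}

\medskip\noindent{\em The RS formula holds for $b<b_g$.} Here
$\phi(b)>be_g$, so we may choose $e_1>e_g$ with $\nu=\phi(b)-be_1>0$. Take
\begin{equation}
g(\xi)=\min\{e^{b\xi},1\}=e^{b\xi}-(e^{b\xi}-1)_+ ,
\end{equation}
and choose $T\ge2$ so that $r_T\le\nu N$. The subtracted term is bounded
by~(\ref{eq:tail}). The term $e^{b\xi}$ is evaluated by
Lemma~\ref{lem:light}. Together they give~(\ref{eq:hyp}) for all
$t\le T+1$, and
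\begin{equation}
\Lambda_{T+1}=\big(\tfrac12n_C+o(1)\big)Z_0(b)e^{-bNe_1}=e^{\nu N+o(N)},
\end{equation}
where $n_C=2$ for even $C$ and $n_C=1$ for odd $C$.

By Lemma~\ref{lem:heavy} with $t^*=T+1$, we have
$X_{T+1}=(2+o(1))\Lambda_{T+1}$. By~(\ref{eq:upper}) and
Lemma~\ref{lem:graph}(b), we also have $X_{T+1}=e^{-bNe_1}Z^*(b)$. Hence
$Z^*(b)=(n_C+o(1))Z_0(b)$, and $N^{-1}\ln Z^*(b)\to\phi(b)$.

\medskip\noindent{\em The free energy freezes for $b\ge b_g$.} For any
$b'<b$ we have
\begin{equation}
e^{b\cE_{\max}}\le Z^*(b)\le Z^*(b')\,e^{(b-b')\cE_{\max}} .
\label{eq:sandwich}
\end{equation}
Use the second inequality with $b'<b<b_g$, and let both tend to $b_g$. This
gives $\cE_{\max}\ge N\phi'(b_g)-o(N)$. With~(\ref{eq:upper}), we obtain
$\cE_{\max}/N\to e_g$. For $b\ge b_g$, let $b'\uparrow b_g$
in~(\ref{eq:sandwich}) to obtain $N^{-1}\ln Z^*(b)\to be_g$.

The formula for $Z$ follows because $\cE(\pm{\bf 1})/N\to\pm\E h$.

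Finally, the number of words with $\cE\ge Ne$ is at most $Z^*(b)e^{-bNe}$,
which gives the upper bound on the complexity. For the lower bound, choose
$b<b_g$ with $\phi'(b)$ slightly larger than $e$. Since $\phi$ is
differentiable, the Gibbs measure on $\cC^*$ concentrates on
$\cE=N\phi'(b)+o(N)$. That shell therefore contains $e^{Ns(b)+o(N)}$ words,
and $s(b)\to\Sigma(e)$ as $\phi'(b)\downarrow e$. This proves
Theorem~\ref{thm:main}. \hfill$\square$

\subsection{The Binary Symmetric Channel}

For the BSC we have $|h|=1$, so a single $K_0$ serves for all $p$. We now
show the dependence on $p$ in the notation.

\begin{theorem}\label{thm:bsc}
For $K\ge K_0(\kappa_0)$ there is a unique $p_c\in(0,1/2)$ with
$e_g(p_c)=1-2p_c$. For $p<p_c$ there is a unique $b_f(p)\in(0,b_g(p))$ with
$\phi(b_f,p)=b_f(1-2p)$. The phases are as follows.
\begin{center}
\begin{tabular}{llll}
\hline
Phase & Region & $\lim N^{-1}\ln Z$\quad & Entropy per spin\\
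\hline
Ferromagnet\quad & $p<p_c$, $b>b_f(p)$ & $b(1-2p)$ & $0$\\
Paramagnet & $p<p_c$, $b<b_f(p)$, or $p\ge p_c$, $b<b_g(p)$\quad
 & $\phi(b,p)$ & $s(b,p)>0$\\
Glass & $p>p_c$, $b>b_g(p)$ & $b\,e_g(p)$ & $0$\\
\hline
\end{tabular}
\end{center}
The Gibbs weight of the transmitted word tends to one in the ferromagnet.
For $b>0$ it is exponentially small in the other two phases. The three
boundaries meet at $(p_c,F(p_c))$, on the Nishimori line. For every
$b\ge F(p_c)$, the ferromagnetic boundary is exactly $p=p_c$.
\end{theorem}

\noindent{\em Proof.} Reversing one field changes only polymers that meet
the $C$ checks of that spin. Coupling the fields for two noise levels and
using~(\ref{eq:lip}), we obtain
\begin{equation}
|\phi(b,p)-\phi(b,p')|\le2C\eps\,|p-p'|\le2K^{-3}|p-p'| .
\end{equation}
Since $s'=-b\phi''\ge-2b$ and $R\ge1/K$, we have $b_g^2\ge(\ln2)/K$. On the
range $b^2\ge(\ln2)/K$, the function $\phi(b,p)/b$ is Lipschitz in $p$ with
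constant less than one. By~(\ref{eq:eg}), so is $e_g(p)$.

It follows that $e_g(p)-(1-2p)$ is continuous and strictly increasing. It
is negative at $p=0$ and positive at $p=1/2$, because
$0=\phi'(0)<e_g\le\tanh(\bar b-1)+2\eps<1$. This defines $p_c$. The point
$b_f$ exists because $\phi/b$ decreases strictly from $+\infty$ to $e_g$ on
$(0,b_g]$.

The limits of $N^{-1}\ln Z$ and the Gibbs weight of ${\bf 1}$ now follow
from Theorem~\ref{thm:main}. The entropies follow because derivatives of
convex functions converge wherever the limit is differentiable.

For the triple point, take $b=F(p)\le\bar b$. The Gibbs measure of a finite
tree code is then the posterior law of the transmitted word. Averaging the
root's posterior mean against its own channel output gives
$\E[h_0\langle S_0\rangle]=\E h_0=1-2p$, which is the Nishimori identity.
Letting the depth grow and using~(\ref{eq:energy}), we find
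$\phi'(F(p),p)=1-2p$. This applies at $p_c$, because
$\tanh F(p_c)=e_g(p_c)<\tanh\bar b$. Thus
$\phi'(F(p_c),p_c)=\phi'(b_g(p_c),p_c)$, and strict convexity gives
$b_g(p_c)=F(p_c)=:b_c$.

The function $\phi/b$ is jointly continuous and has a unique minimizer in
$b$. Hence $b_g(p)$ and $b_f(p)$ both tend to $b_c$ as $p\to p_c$. Lastly,
for $p<p_c$ the Lipschitz bound gives
\begin{equation}
\frac{\phi(b_c,p)}{b_c}\le1-2p_c+(p_c-p)<1-2p .
\end{equation}
So $b_f(p)<b_c$, and the boundary is vertical for $b\ge b_c$.
\hfill$\square$

\medskip
The value $p_c$ is the zero of the RS entropy on the Nishimori line, in
agreement with the Maxwell construction~\cite{GMU}. The energy jumps across
the line $b_f(p)$. Across the line $b_g(p)$ it is continuous, while the
specific heat drops to zero.

The theorem also explains RS reentrance of the kind reported in~\cite{MS}.
The RS critical line compares $1-2p$ with $\phi(b,p)/b$ at all
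temperatures. For $b_c<b\le\bar b$, equation~(\ref{eq:eg}) gives
$\phi(b,p_c)/b>1-2p_c$. The RS criterion therefore loses the ferromagnet
strictly before $p_c$. It does so by counting states of negative entropy,
which by~(\ref{eq:upper}) do not exist.

At $p=1/2$ the received word is uniform. Theorem~\ref{thm:main} then states
that its Hamming distance to the code is $N(1-e_g)/2+o(N)$. This is the
exact distortion of the code as a quantizer, which was known to approach
the rate-distortion bound as the degrees grow~\cite{MY}.

\section{Conclusions and Future Perspectives}
\label{sec:disc}

We have proved the frozen one step RSB formula for the free energy, the
ground state and the complexity of regular LDPC codes of large fixed
connectivity. For the BSC this fixes the whole equilibrium phase diagram in
terms of one solution of the RS equations.

Several questions remain. Large $K$ is used both for the convergence of the
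polymer expansion and for the cancellation of the heavy sets, so codes such
as $C=3$, $K=4$ need a further idea. Unbounded fields, as on the Gaussian
channel, would require an expansion that tolerates rare large activities.
In the glass we have obtained the free energy and the vanishing of the
entropy, but not the Poisson--Dirichlet law expected for the weights of the
codewords. Finally, our results concern equilibrium. They do not locate the
dynamical line studied in~\cite{MS}, and they do not provide a decoder that
works beyond it.

\section*{Appendix A - Properties of the Random Graph}

We prove Lemma~\ref{lem:graph}. Part (a) is a standard expansion
estimate~\cite{SS}, included to keep track of the constants.

{\em Part (a).} Take $j\le M/(32C)$ checks and expose their $Kj$ edges in
turn. Each edge reaches a spin already visited with conditional probability
at most $Kj/N=Cj/M$. Put $x=16Cj/M\le1/2$. The probability of at least
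$Kj/4$ repetitions is at most $2^{Kj}(Cj/M)^{Kj/4}=x^{Kj/4}$. There are at
most $(16eC/x)^j$ such sets of checks. For large $K$, the union bound is
therefore at most $\sum_{j\le M/(32C)}(16Cj/M)^j$, which tends to zero.
With fewer than $Kj/4$ repetitions, at least $Kj/2$ spins are reached
exactly once. Since $\alpha\le1/(32C)$, this proves (a).

{\em Part (b).} Exchange the roles of spins and checks in the argument
above, using $C\ge\kappa_0K$. W.h.p., every configuration with
$j\le N/(32K)$ negative spins violates at least $Cj/2$ checks.

For $N/(32K)<j\le4dN$, use independent sockets. A check is violated with
probability at least $(1-e^{-1/16})/2>0.03$. By Hoeffding's inequality,
fewer than $M/64$ checks are violated with probability at most
$e^{-M/3000}$. There are at most $e^{H(4d)N}\le e^{M/10^4}$ such
configurations. So w.h.p.\ every $S$ with $j\le4dN$ negative spins
satisfies
\begin{equation}
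\#\{\mu:\chi_\mu(S)=-1\}\ge\min\{Cj/2,\ M/64\}.
\label{eq:violate}
\end{equation}
For even $K$ this gives (b), since $\cC=-\cC$. For odd $K$, a configuration
with fewer than $dN$ positive spins is a codeword with probability at most
$2^{-M}e^{o(N)}$. A union bound excludes all of them.

{\em Part (c).} Put $r=|Q|$. If $r\ge M/64$, the number of all unbalanced
configurations is at most $2e^{H(d)N}\le2e^{r/100}$.

If $r<M/64$, let $G$ be the set of configurations that satisfy the checks
outside $Q$ and have at most $2dN$ negative spins. A product of two
elements of $G$ has at most $4dN$ negative spins. By~(\ref{eq:violate}) it
then has at most $2r/C\le2dN$ of them. Hence $G$ is a group, and each of
its elements has at most $2r/C$ negative spins.

A coordinate that is negative somewhere in $G$ is negative in half of $G$.
There are thus at most $4r/C$ such coordinates, and
$|G|\le2^{4r/C}\le e^{r/100}$. Among the configurations that satisfy the
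checks outside $Q$, those with fewer than $dN$ positive spins lie in a
single coset of $G$. This proves (c).

{\em Part (d).} With independent sockets, a check deviates by more than
$d/4$ with probability at most $2e^{-Kd^2/32}$. The union bound over $S$ is
$e^{o(N)}2^{N+M}(2e^{-Kd^2/32})^{qM}$, which tends to zero for large $K$.

\section*{Appendix B - Equivalence with the RS Equations}

We prove Lemma~\ref{lem:bethe}. If all $|\hat x_j|\le1/C$, then
$|x|\le\bar b+1$. The next iterate of~(\ref{eq:rs}) then has
$|\hat x|\le\tanh^{-1}(\theta^{K-1})\le1/C$. On this set, one step of the
recursion has Lipschitz constant at most
$K^2\theta^{K-2}/(1-\theta^2)\le1/2$ in the supremum norm. On the infinite
tree with independent fields, the recursion therefore converges uniformly
to a limit that does not depend on the starting point in this set. The same
bound shows that the limit is uniformly Lipschitz in $b$. This proves
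existence and uniqueness for~(\ref{eq:rs}).

To obtain~(\ref{eq:energy}), write
$\tanh\hat x_j=\prod_{k=1}^{K-1}\tanh x_{jk}$ in the first term
of~(\ref{eq:phi}). As a function of $x_{11}$, the argument of the logarithm
is proportional to $1+\tanh x_0\prod_k\tanh x_{1k}$. Here
$x_0=bh+\sum_{j\ge2}\hat x_j$ is an independent copy of $x$. Each variable
$x_{jk}$ thus contributes to the derivative in $b$ exactly as one variable
$x_k$ does in the second logarithm.

There are $C(K-1)$ contributions of the first kind. The second kind enters
with total coefficient $-\kappa(K-1)K=-C(K-1)$, so they cancel. The
explicit dependence on $b$ leaves~(\ref{eq:energy}) for almost every $b$,
and hence for every $b$ by continuity.

On the finite graph, $d\ln Z_0/db=\sum_ih_im_i$, where
\begin{equation}
m_i=\tanh bh_i+\frac{\partial\ln\Xi}{\partial z_i}\Big|_{z=bh}.
\end{equation}
Only clusters containing a check of spin $i$ depend on $z_i$. Discard all
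polymers that are not contained in the ball of radius $2\ell$ about $i$.
Every cluster lost in this way that depends on $z_i$ has $\|\Gamma\|>\ell$.
By~(\ref{eq:kp}) and Cauchy's estimate on a disc of radius $1/2$, the value
of $m_i$ changes by at most $2C\eps e^{-\ell}$.

For fixed $\ell$ and large $N$, every connected set of checks in the ball
is a polymer. By~(\ref{eq:dual}), the modified $m_i$ is then the exact
magnetization of the code defined by the checks of the ball. For all but
$o(N)$ spins the ball is a tree, w.h.p. In that case the magnetization is
given by $\ell$ iterations of~(\ref{eq:rs}) from $\hat x=0$.

Apply the law of large numbers to these local functions of the fields, and
then let $\ell\to\infty$. This gives $N^{-1}\sum_ih_im_i\to\phi'(b)$ in
probability. The $m_i$ are bounded, and
$N^{-1}\ln Z_0(0)=R\ln2=\phi(0)$. Integration in $b$ therefore gives
$N^{-1}\ln Z_0(b)\to\phi(b)$.

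It follows that $N^{-1}\ln\Xi(bh)\to\psi(b)$. These functions are analytic
and bounded by $\eps$ within distance $1/2$ of $[0,\bar b]$ in the complex
plane. Apply Vitali's theorem to their expectations on the event of
Lemma~\ref{lem:graph}. The limit $\psi$ is analytic and obeys the same
bound, and Cauchy's estimates give the bounds on $\psi'$ and $\psi''$.

\section*{Appendix C - The Light Sets}

We prove Lemma~\ref{lem:light}. We may assume that each value of $|h|$ is
taken at no fewer than $cN$ sites. Summing over the spins gives
\begin{equation}
A_t(z)=2^{-M}\sum_{u\ {\rm light},\ u\cap Q_t=\emptyset}\
\prod_{i\in\delta(u)}2\sinh z_i\prod_{i\notin\delta(u)}2\cosh z_i .
\label{eq:At}
\end{equation}
Let $\Xi_t$ be the polymer sum with $\lambda_\mu=0$ on $Q_t$. Then
$\Xi_{T+1}=\Xi$, and $|\ln\Xi_t-\ln\Xi|\le2\eps r_t$ by~(\ref{eq:lip}).

The components of a light set are polymers. Thus the light sets are
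obtained from $\Xi_t$ by removing the sets that are heavy in some block,
which we do by inclusion and exclusion. For a nonempty set $J$ of blocks
outside $Q_t$, give the checks of each $B_s\in J$ a common fugacity
$\lambda_s$. By~(\ref{eq:lip}) and Cauchy's estimate on $|\lambda_s|=e$,
the coefficient of $\prod_J\lambda_s^{k_s}$ has modulus at most
$|\Xi_t|\prod_Je^{2\eps|B_s|-k_s}$. The sets that are heavy in all blocks
of $J$ therefore contribute at most
\begin{equation}
|\Xi_t|\prod_{B_s\in J}2e^{-(\alpha-2\eps)|B_s|}=o(1)\,|\Xi_t| .
\end{equation}
Since $T$ is fixed, we conclude that uniformly on $\mathcal D$,
\begin{equation}
A_t(z)=(1+o(1))\,2^{-M}\,\Xi_t(z)\prod_i2\cosh z_i .
\label{eq:AXi}
\end{equation}
This proves the first assertion.

Now let $z_i=bh_i+\ii y_i$ be as in the lemma. Reducing each $y_i$ modulo
$\pi$ to $[-\pi/2,\pi/2]$ can change only the sign of $A_t$. After this
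reduction $|y_i|$ depends only on $|h_i|$. Hence $y_*=\max_i|y_i|$ is
attained at no fewer than $cN$ sites. We use
\begin{equation}
|\sinh z_i|\le\cosh bh_i,\qquad
|\cosh z_i|=\big(\cosh^2bh_i-\sin^2y_i\big)^{1/2}
\le e^{-c'y_i^2}\cosh bh_i .
\end{equation}

Suppose that $y_*\ge1/4$. A light set has
$|\delta(u)|\le K\alpha M\le cN/2$, so at least $cN/2$ of the maximizing
sites lie outside $\delta(u)$. Bounding~(\ref{eq:At}) term by term and
using $|\ln\Xi|\le\eps M$ gives
\begin{equation}
|A_t(z)|\le Z_0(b)\exp\big[\eps M+H(\alpha)M-cc'N/32\big].
\end{equation}
For large $K$ the exponent is negative and proportional to $N$. This case
includes $y=0$, $\eta=1$.

Suppose that $0<y_*<1/4$. Consider $\ln\Xi_t$ at the fields
$bh_i+\tau y_i/y_*$, as a function of $\tau$. It is analytic and bounded by
$\eps M$ for $|\tau|\le1/2$, and it is real for real $\tau$. At
$\tau=\ii y_*$, only the even Taylor terms contribute to its real part.
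This real part therefore exceeds the value at $\tau=0$ by at most
\begin{equation}
\eps M\sum_{k\ge1}(2y_*)^{2k}\le6\eps My_*^2 .
\end{equation}
The product of hyperbolic cosines in~(\ref{eq:AXi}) decreases in modulus by
a factor of at least $e^{cc'Ny_*^2}$, which outweighs this gain for large
$K$. Hence $|A_t(z)|\le(1+o(1))e^{2\eps r_t}Z_0(b)$. For $y_*=0$ the same
bound follows directly from~(\ref{eq:AXi}). This completes the proof.

\begin{thebibliography}{99}
\bibitem{Gallager} R. G. Gallager, IRE Trans. Inf. Theory {\bf 8}, 21 (1962).
\bibitem{Sourlas} N. Sourlas, Nature {\bf 339}, 693 (1989).
\bibitem{KMS} Y. Kabashima, T. Murayama and D. Saad, Phys. Rev. Lett.
{\bf 84}, 1355 (2000).
\bibitem{Nishimori} H. Nishimori, Prog. Theor. Phys. {\bf 66}, 1169 (1981).
\bibitem{Montanari} A. Montanari, {\em The glassy phase of Gallager codes},
Eur. Phys. J. B {\bf 23}, 121 (2001).
\bibitem{Derrida} B. Derrida, Phys. Rev. B {\bf 24}, 2613 (1981).
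\bibitem{MR} T. Mora and O. Rivoire, Phys. Rev. E {\bf 74}, 056110 (2006).
\bibitem{NSB} I. Neri, N. S. Skantzos and D. Boll\'e, arXiv:0803.2580.
\bibitem{Huang} H. Huang, arXiv:1407.0779.
\bibitem{MS} G. Migliorini and D. Saad, {\em Finite-connectivity spin-glass
phase diagrams and low density parity check codes}, arXiv:cond-mat/0507458.
\bibitem{Tight} A. Montanari, IEEE Trans. Inf. Theory {\bf 51}, 3221 (2005).
\bibitem{KM} S. Kudekar and N. Macris, {\em Decay of correlations for
sparse graph error correcting codes}, arXiv:0903.1842.
\bibitem{GMU} A. Giurgiu, N. Macris and R. Urbanke, {\em Spatial coupling
as a proof technique}, arXiv:1301.5676.
\bibitem{MV} N. Macris and M. Vuffray, {\em The Bethe free energy allows to
compute the conditional entropy of graphical code instances. A proof from
the polymer expansion}, arXiv:1310.1294.
\bibitem{MB} G. Miller and D. Burshtein, IEEE Trans. Inf. Theory {\bf 47},
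2696 (2001).
\bibitem{MY} Y. Matsunaga and H. Yamamoto, IEEE Trans. Inf. Theory
{\bf 49}, 2225 (2003).
\bibitem{MRRSW} J. Mosheiff, N. Resch, N. Ron-Zewi, S. Silas and
M. Wootters, {\em LDPC codes achieve list decoding capacity}, Proc. FOCS
(2020).
\bibitem{BBCR} A. Braunstein, L. Budzynski, S. Crotti and
F. Ricci-Tersenghi, arXiv:2207.00504.
\bibitem{Placke} B. Placke, G. M. Sommers, N. P. Breuckmann, T. Rakovszky
and V. Khemani, arXiv:2507.13342.
\bibitem{ILL} R. Impagliazzo, L. A. Levin and M. Luby, {\em Pseudo-random
generation from one-way functions}, Proc. STOC (1989).
\bibitem{CT} T. M. Cover and J. A. Thomas, {\em Elements of Information
Theory}, 2nd ed. (Wiley, 2006), Sec. 11.1.
\bibitem{BCKL} C. Borgs, J. Chayes, J. Kahn and L. Lov\'asz, Random Struct.
Algorithms {\bf 42}, 1 (2013).
\bibitem{KP} R. Koteck\'y and D. Preiss, Commun. Math. Phys. {\bf 103}, 491
(1986).
\bibitem{Hoeffding} W. Hoeffding, J. Am. Stat. Assoc. {\bf 58}, 13 (1963).
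\bibitem{SS} M. Sipser and D. A. Spielman, IEEE Trans. Inf. Theory
{\bf 42}, 1710 (1996).
\end{thebibliography}

\end{document}
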